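# The Hausdorff dimension of graphs of lacunary series with arbitrary frequencies and phases

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix $0<\alpha<1$. For $b>1$, $\lambda=b^{-\alpha}$ and a 1-periodic function $\phi$, put
$$W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx).$$
The expected Hausdorff dimension of the graph of $W$ is $2-\alpha=2+\log\lambda/\log b$.

**Previous results.** Shen [S] proved this formula for $\phi(x)=\cos 2\pi x$ and every integer $b$. It has since been extended to a dichotomy: either $W$ is as smooth as $\phi$, or its graph has dimension $2-\alpha$. The dichotomy is known

- for integer $b$ and analytic $\phi$ (Ren and Shen [RS]);
- for integer $b$ and $\phi\in C^s$, $s>1$ (Li, Pan, Tong and Xu [LPTX, Theorem F]);
- for real $b$ and analytic $\phi$ (the preprint [A]; I have seen its statement but not its proofs).

For box dimension, the dichotomy holds for all Lipschitz $\phi$ (Hu and Lau [HL]).

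When phases are inserted in the cosine series, Hunt [Hu] obtained dimension $2-\alpha$ for almost every sequence of phases. Mauldin and Williams [MW] obtained the lower bound $2-\alpha-C/\log b$ for all phases and large $b$. Frequencies with $b_{n+1}/b_n\to\infty$ were treated by Besicovitch and Ursell [BU] and by Barański [B].

**New results.** We show that the formula needs neither geometric frequencies nor any condition on the phases. Say that an $\alpha$-Hölder function $f$ has *full dimension* if, for every measurable $E\subset\mathbb R$ of positive Lebesgue measure,
$$\dim_H\operatorname{graph}(f|_E)=2-\alpha\qquad\text{and}\qquad \dim_H f(E)=1 .$$

**Theorem 1.** *Let $b_n>0$ and $a_n,\theta_n\in\mathbb R$ satisfy*
$$1<q\le b_{n+1}/b_n\le Q,\qquad A^{-1}\le |a_n|\,b_n^{\alpha}\le A$$
*for some constants $q,Q,A$. Then $f(x)=\sum_{n\ge0}a_n\cos2\pi(b_nx+\theta_n)$ has full dimension.*

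In particular, Hunt's formula holds for every real $b>1$ and every sequence of phases. Some upper bound on the gaps is necessary, by [B].

For general $\phi$ we obtain a theorem that contains all three dichotomies above.

**Theorem 2.** *Let $b>1$ be real and let $\phi$ be 1-periodic and Lipschitz. If $1/b$ is an algebraic integer, assume in addition that $\phi\in C^s$ for some $s>1+\log(\lambda b)/\log M_b$, where $M_b>1$ is the largest modulus of a conjugate of $1/b$.*

*(a) Either $W$ has full dimension, or*
$$W(x)=W(0)-\sum_{j\ge1}\lambda^{-j}\big(\phi(b^{-j}x)-\phi(0)\big).\tag{1.1}$$
*In the latter case $W$ is Lipschitz, and it is $C^k$ ($k\geq1$) or analytic whenever $\phi$ is.*

*(b) If $\phi$ is nonconstant and $b^j\notin\mathbb Q$ for all $j\ge1$, then $\sum_n\lambda^n\phi(b^nx+\theta_n)$ has full dimension for every sequence $(\theta_n)$.*

Thus Lipschitz regularity suffices for every integer, rational or transcendental $b$. I do not know whether it suffices when $1/b$ is an algebraic integer. It cannot be weakened to a Hölder condition:

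**Theorem 3.** *For every integer $b\ge2$ and all $0<\alpha<\sigma<1$ there is a 1-periodic $\sigma$-Hölder function $\phi$ such that the graph of $W$ over $[0,1]$ has box dimension $2-\alpha$ and Hausdorff dimension less than $2-\alpha$.*

**Method.** Let $\beta$ be the least entropy dimension of the distribution of $f$, over all intervals. It suffices to prove $\beta=1$ (§2). If $\beta<1$, two entropy-minimizing translates of $f$ that nearly agree at small scales determine each other (§3). So the finite differences formed from such translates have entropy dimension at most $\beta$. We then find a translation for which a finite difference of $f$ is nearly linear, and hence has entropy dimension close to 1 (§§4–6).

The multiscale use of entropy follows Hochman and Shmerkin [HS]. Proposition 5 is in the spirit of Hochman's inverse theorem [Ho] and of Wu's comparison of nearby projections [Wu], which is also used in [LPTX]. We prove it directly by Gaussian smoothing, and use none of the dimension results cited above.

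**Notation.** Logarithms and entropies are to base 2. We write $\|x\|=\operatorname{dist}(x,\mathbb Z)$, $e(x)=\exp(2\pi\sqrt{-1}\,x)$ and $\Delta_ug(x)=g(x+u)-g(x)$. The Lebesgue average over $J$ is $\operatorname{avg}_J$, and $X_I$ is a uniform random point of the interval $I$.

For a bounded random variable $Y$, put $[Y]_t=\lfloor2^tY\rfloor$. The entropy $H([Y]_t)$ changes by $O(1)$ if $t$ changes by $O(1)$, or if $Y$ changes by a constant plus $O(2^{-t})$.

## 2. From entropy to dimension

Let $f:\mathbb R\to\mathbb R$ be $\alpha$-Hölder. After multiplying by a constant we may assume $|f(x)-f(y)|\le|x-y|^\alpha$. Define
$$H_t(g,I)=H\big([\,|I|^{-\alpha}g(X_I)]_t\big),\qquad \beta=\liminf_{t\to\infty}\ \inf_{|I|\le1}\frac{H_t(f,I)}t .$$
There is a nondecreasing function $\epsilon(t)=o(t)$ such that
$$\beta t-\epsilon(t)\le H_t(f,I)\le t+2\qquad(t\ge0,\ |I|\le1).\tag{2.1}$$

**Proposition 4.** *If $\beta=1$, then $f$ has full dimension.*

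*Proof.* We use a submultiplicativity argument in the style of Peres and Solomyak [PS]. Let $\nu_I$ be the law of $f(X_I)$. For $p>0$ put
$$S(I,s)=\sum_{j\in\mathbb Z}\nu_I\big([js,(j+1)s)\big)^{1+p},\qquad S_k=\sup_{|I|\le1}S\big(I,(2^{-k}|I|)^\alpha\big)\le1.$$
Cut $I$ into $2^k$ equal intervals $J$, and let $s=|J|^\alpha$. For a cell $D$ of mesh $2^{-\alpha l}s$, let $m_D$ be the proportion of the $J$ for which $f(J)$ meets $D$. By Jensen's inequality,
$$\nu_I(D)^{1+p}\le m_D^{\,p}\sum_J2^{-k}\nu_J(D)^{1+p}.$$
If $f(J)$ meets $D$, then $m_D\le\nu_I([y-3s,y+3s])$ for every $y\in f(J)$. Summing over $D$ and then using Hölder's inequality gives
$$S(I,2^{-\alpha l}s)\le S_l\int\nu_I([y-3s,y+3s])^p\,d\nu_I(y)\le7^pS_l\,S(I,s).$$
Hence $S_{k+l}\le7^pS_kS_l$.

Given a small $\eta>0$, choose $l$ so that $\log7\le\eta\alpha l$ and $H_{\alpha l}(f,I)\ge(1-\eta)\alpha l$ whenever $|I|\le1$. As $p\to0$, the quantity $-p^{-1}\log\sum x_j^{1+p}$ tends to the Shannon entropy, uniformly over probability vectors $(x_j)$ of bounded length. So $S_l\le2^{-p(1-2\eta)\alpha l}$ for some $p>0$. Therefore
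$$S_k\le C2^{-p(1-3\eta)\alpha k}\qquad(k\ge0).\tag{2.2}$$

Let $\mu$ be the lift to the graph of Lebesgue measure on a unit interval. Cut that interval into pieces $I$ of length $2^{-n}$. Consider the rectangles $R=I\times D$, where $D$ is a cell of mesh $2^{-\alpha\lfloor n/\alpha\rfloor}\asymp2^{-n}$. By (2.2),
$$\sum_R\mu(R)^{1+p}\le2^{-np}S_{\lfloor n/\alpha\rfloor-n}\le C2^{-npd},\qquad d=1+(1-3\eta)(1-\alpha).$$
For $d'<d$, the rectangles with $\mu(R)>2^{-nd'}$ thus have total mass at most $C2^{-np(d-d')}$. By Borel–Cantelli and the mass distribution principle, every set of positive $\mu$-measure has dimension at least $d'$.

In the same way, (2.2) shows that sets of positive $\nu_I$-measure have dimension at least $1-3\eta$. Now let $\eta\to0$. The upper bound $2-\alpha$ holds for every $\alpha$-Hölder graph. ∎

## 3. Rigidity of minimizing translates

**Proposition 5.** *Assume $\beta<1$. Let $N\to\infty$ along a sequence of integers. For each $N$ let $u\in\mathbb R$, and let $I$ be an interval with $|I|\le1$. Put*
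$$X=X_I,\qquad Y=|I|^{-\alpha}f(X),\qquad Z=|I|^{-\alpha}f(X+u),$$
*and let $\mathcal A_k$ be the partition of $I$ into $2^{\lceil k/\alpha\rceil}$ equal intervals. Suppose that*

*(i) $H([Y]_N)$ and $H([Z]_N)$ are at most $\beta N+o(N)$;*

*(ii) for each $\eta>0$, for all but $o(N)$ integers $k\in[0,N)$, the oscillation of $Z-Y$ on every atom of $\mathcal A_k$ is at most $\eta2^{-k}$.*

*Then $H([Z]_N\mid[Y]_N)=o(N)$.*

*Proof.* Both $Y$ and $Z$ oscillate by at most $2^{-k}$ on atoms of $\mathcal A_k$. Write
$$\langle c_k\rangle=\limsup_N\frac1N\sum_{0\le k<N}c_k .$$
For positive integers $K$, the symbol $\delta_K$ denotes various quantities that are independent of $N$ and tend to $0$ as $K\to\infty$.

Let $G$ be a standard Gaussian variable independent of $X$, with density $\gamma$. Put
$$\rho_t=\mathbb E[G\mid2^tY+G],\qquad \rho_{t,k}=\mathbb E[G\mid2^tY+G,\mathcal A_k].$$
A tilde marks the corresponding object for $Z$, formed with the same $G$. Every estimate proved for $Y$ also holds for $Z$.

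**Step 1: $\rho_t$ is determined locally.** The Guo–Shamai–Verdú identity [GSV] states that, for $Y$ of finite variance, the mutual information in nats satisfies
$$\frac d{ds}\,\mathrm I(Y;\sqrt sY+G)=\tfrac12\,\mathbb E\big(Y-\mathbb E[Y\mid\sqrt sY+G]\big)^2 .$$
In bits, with $s=4^t$, this reads $\frac d{dt}\mathrm I(Y;2^tY+G)=1-\mathbb E\rho_t^2$.

For any bounded $V$ independent of $G$ we have $\mathrm I(V;V+G)=H(\lfloor V\rfloor)+O(1)$. Indeed, $\mathrm I(V;V+G\mid\lfloor V\rfloor)\le1/2$, because the conditional variance of $V$ is at most 1. Also
$$H(\lfloor V\rfloor\mid V+G)\le H(\lfloor V\rfloor-\lfloor V+G\rfloor)=O(1),$$
because the last integer variable has bounded first moment. So, with an absolute error constant,
$$H([Y]_m)-H([Y]_k)=\int_k^m(1-\mathbb E\rho_t^2)\,dt+O(1).\tag{3.1}$$

Condition on an atom $J$ of $\mathcal A_k$. Then $[Y]_k$ takes at most two values, and $[Y]_{k+K}$ has entropy $H_{K'}(f,J)$ for some $K'\in(K-1,K]$. By (2.1), and (3.1) applied to this conditional law, we have everywhere
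$$V_k:=\frac1K\int_k^{k+K}\mathbb E[\rho_{t,k}^2\mid\mathcal A_k]\,dt\le1-\beta+\delta_K .$$
On the other hand, (i) and (3.1) give $N^{-1}\int_0^N\mathbb E\rho_t^2\,dt\ge1-\beta-o(1)$. Since $\mathbb E\rho_{t,k}^2=\mathbb E\rho_t^2+\|\rho_{t,k}-\rho_t\|_2^2$, it follows that
$$\Big\langle\frac1K\int_k^{k+K}\|\rho_{t,k}-\rho_t\|_2^2\,dt\Big\rangle\le\delta_K,\qquad\big\langle\,\mathbb E|V_k-(1-\beta)|\,\big\rangle\le\delta_K.\tag{3.2}$$

**Step 2: comparison of $Y$ and $Z$.** On an atom $J$ of $\mathcal A_k$, Bayes' formula gives
$$\rho_{t,k}=G+\frac{\int_Jw(x)\gamma(G+w(x))\,dx}{\int_J\gamma(G+w(x))\,dx},\qquad w(x)=2^t\big(Y(X)-Y(x)\big).$$
For $t\le k+K$, both $w$ and the quotient are bounded by $2^K$. For $k$ as in (ii), replacing $Y$ by $Z$ changes $w$ by at most $2^K\eta$.

For fixed $K$ and bounded $G$, the quotient is uniformly continuous in $w$ for the supremum norm. So for these $k$ and $t$, the norm $\|\rho_{t,k}-\tilde\rho_{t,k}\|_2$ is uniformly small when $\eta$ is small. Combine this with (3.2), then let $\eta\to0$ and $K\to\infty$. We obtain
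$$\frac1N\int_0^N\|\rho_t-\tilde\rho_t\|_2^2\,dt\longrightarrow0.\tag{3.3}$$

**Step 3: a function with positive derivative.** Write $\rho_t=r_t(2^tY+G)$. The function $r_t$ has at most linear growth, since $Y$ is bounded. Define
$$\Theta_t(y)=\int r_t(z)\gamma(z-2^ty)\,dz,\qquad T_t=2^{-t}\Theta_t'(Y),\qquad R_t=\mathbb E[\rho_t^2\mid X]^{1/2}.$$
Then $\Theta_t(Y)=\mathbb E[\rho_t\mid X]$ and $T_t=\mathbb E[G\rho_t\mid X]$. Moreover $\|T_t\|_2\le\|R_t\|_2\le1$.

For $j=1,2$, the integral $\int\gamma^{(j)}(z-a)^2\gamma(z)^{-1}dz$ is bounded on $|a|\le1$. So Cauchy–Schwarz gives
$$|\Theta_t^{(j)}(y)|\le C2^{jt}R_t\qquad\text{for }|y-Y|\le2^{-t},\ j=1,2.\tag{3.4}$$
We claim that
$$\Big\langle\,\mathbb E\Big|\frac1{K^2}\int_k^{k+K^2}T_t\,dt-(1-\beta)\Big|\,\Big\rangle\le\delta_K.\tag{3.5}$$
Put $B_k=K^{-1}\int_k^{k+K}T_t\,dt$. The average in (3.5) is the mean of $B_k,B_{k+K},\dots,B_{k+(K-1)K}$. The claim follows from three facts.

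- By (3.4), $|T_t(x)-T_t(x')|\le C2^{t-k-K}R_t(x)$ when $t\le k+K$ and $x,x'$ lie in one atom of $\mathcal A_{k+K}$. Hence $\|B_k-\mathbb E[B_k\mid\mathcal A_{k+K}]\|_2\le C/K$.
- The differences $\mathbb E[B_k\mid\mathcal A_{k+K}]-\mathbb E[B_k\mid\mathcal A_k]$ have $L^2$ norm at most 1, and they are orthogonal along a progression of step $K$. A mean of $K$ of them therefore has norm at most $K^{-1/2}$.
- Since $\mathbb E[G\rho_{t,k}\mid\mathcal A_k]=\mathbb E[\rho_{t,k}^2\mid\mathcal A_k]$, we have $\|\mathbb E[B_k\mid\mathcal A_k]-V_k\|_1\le K^{-1}\int_k^{k+K}\|\rho_t-\rho_{t,k}\|_2\,dt$. By (3.2), $\langle\|\mathbb E[B_k\mid\mathcal A_k]-(1-\beta)\|_1\rangle\le\delta_K$.

**Step 4: recovering $Z$ from $Y$.** Fix $0<\delta<1$. Since $\beta<1$, (3.5) provides $M=K^2$ such that
$$\Big\langle\mathbb P\Big(\int_k^{k+M}\tilde T_t\,dt<1\Big)\Big\rangle\le\delta .$$
Define the deterministic function $F_k=\int_k^{k+M}2^{k-t}\Theta_t\,dt$, and likewise $\tilde F_k$. For integers $m\geq L\ge M$, let $\Omega_k$ be the event on which the following hold:

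1. $\tilde F_k'(Z)\ge2^k$;
2. $|F_k'(y)|\le2^{k+L}$ and $|\tilde F_k''(z)|\le2^{2k+L-1}$ whenever $|y-Y|,|z-Z|\le2^{-k-L}$;
3. $|F_k(Y)-\tilde F_k(Z)|\le2^{-m}$.

Condition 1 says exactly that $\int_k^{k+M}\tilde T_t\,dt\ge1$. By (3.4) and Markov's inequality, we can fix $L=L(M,\delta)$ so that condition 2 fails with probability at most $\delta$. Then fix $m\ge L/\delta$. By (3.3), the average probability that condition 3 fails tends to zero. So $\langle\mathbb P(\Omega_k^c)\rangle\le2\delta$.

Suppose $x,x'\in\Omega_k$ give the same values of $[Y]_{k+m}$ and of $[Z]_{k+L}$. Then $\tilde F_k'\ge2^{k-1}$ between $Z(x)$ and $Z(x')$, so
$$2^{k-1}|Z(x)-Z(x')|\le2^{1-m}+|F_k(Y(x))-F_k(Y(x'))|\le2^{L+1-m}.$$
On $\Omega_k$, these two values therefore leave at most $2^{L+3}$ possibilities for $[Z]_{k+m}$. Conditioning on the indicator of $\Omega_k$ and on $[Z]_{k+L}$, we get
$$H\big([Z]_{k+m}\mid[Z]_k,[Y]_{k+m}\big)\le1+L+(L+3)+m\,\mathbb P(\Omega_k^c).$$
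Apply the chain rule along each residue class modulo $m$, and average over the classes. This gives
$$\limsup_N\frac1NH([Z]_N\mid[Y]_N)\le\frac{2L+4}m+2\delta\le8\delta .$$
Since $\delta$ is arbitrary, the proof is complete. ∎

## 4. A criterion for full dimension

We first locate scales at which most intervals are minimizing.

**Lemma 6.** *There are intervals $J_i$ with $|J_i|\le1$, and numbers $t_i>0$ with $t_i/|J_i|\to0$, such that for all integers $0\le N\le k$,*
$$\limsup_{i\to\infty}\ \operatorname{avg}_{x\in J_i}H_N\big(f,[x,x+2^{k/\alpha}t_i]\big)\le\beta N+\epsilon(k)+2 .$$

*Proof.* For integers $n,N\ge0$ and $t=2^{-n/\alpha}|J|$ we have
$$H_{n+N}(f,J)-H_n(f,J)\ge\operatorname{avg}_{x\in J}H_N(f,[x,x+t])-1-(N+2)2^{-n/\alpha}.\tag{4.1}$$
To see this, let $Y=|J|^{-\alpha}f(X_J)$, and let $\mathcal P$ be the partition of $J$ by a grid of mesh $t$. On each atom, $[Y]_n$ takes at most two values. Hence
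$$H([Y]_{n+N}\mid[Y]_n)\ge H([Y]_{n+N}\mid\mathcal P)-1 .$$
Discard the incomplete atoms and average over translations of the grid. This gives (4.1).

Choose $J_i$ and integers $N_i\to\infty$ such that $w_i(n):=H_n(f,J_i)-\beta n$ satisfies $w_i(N_i)=o(N_i)$. Choose positive $\delta_i\to0$ with $w_i(N_i)-\delta_iN_i\to-\infty$. Let $n_i$ minimize $w_i(n)-\delta_in$ over the integers $0\le n\le N_i$. Since $w_i(n)\ge-n$, we have $n_i\to\infty$.

Fix $N\le k$. By minimality,
$$w_i(n_i)-w_i(n_i-k)\le\delta_ik=o(1).$$
By (4.1) and (2.1),
$$w_i(n_i)-w_i(n_i-k+N)\ge-\epsilon(k)-1-o(1).$$
Subtract these, and apply (4.1) with $n=n_i-k$. This proves the lemma with $t_i=2^{-n_i/\alpha}|J_i|$. ∎

From now on let
$$f=\sum_{m\ge0}f_m,\qquad f_m(x)=a_m\phi(b_mx+\theta_m),$$
where $\phi$ is 1-periodic and Lipschitz, $|a_m|\le Ab_m^{-\alpha}$ and $1<q\le b_{m+1}/b_m\le Q$. Such an $f$ is $\alpha$-Hölder, because $\sum_m b_m^{-\alpha}\min(1,b_ms)\le Cs^\alpha$.

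**Property (P).** Whenever $m_i\to\infty$ and $J_i$ are intervals with $b_{m_i}|J_i|\to\infty$, the following holds along a subsequence. There are constants $C,c,\kappa>0$ and an integer $r\ge1$ such that, for infinitely many positive integers $\ell$, one can choose $v\in\mathbb R$ and an integer $\ell'\in[-1,\ell/2]$ for which, with
$$n=m_i-\ell,\qquad u=v/b_n,\qquad h=\sum_{m\le n+\ell'}\Delta_u^rf_m,$$
we have, for all large $i$:

- **(P1)** $\|ub_{n+j}\|\le C2^{-\kappa j}$ for $0\le j\le\ell/2$;
- **(P2)** $\|\Delta_u^rf-h\|_\infty\le Cb_n^{-\alpha}q^{-\alpha\ell/2}$;
- **(P3)** $\|\Delta_u^rf_m'\|_\infty\le Cb_n^{1-\alpha}2^{-\kappa|m-n|}$ for $m\le n+\ell'$;
- **(P4)** $\operatorname{avg}_{J_i}|h'|\ge cb_n^{1-\alpha}$.

Note that (P2) is automatic when $\ell'=\lfloor\ell/2\rfloor$. After decreasing $\kappa$, (P3) is automatic for $m\le n$.

**Proposition 7.** *If $f$ has property (P), then $\beta=1$, and so $f$ has full dimension.*

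*Proof.* Suppose $\beta<1$, and fix $\eta>0$ with $1-4\eta>\beta$. Take $J_i,t_i$ from Lemma 6. Let $m_i$ be the largest $m$ with $b_mt_i\le1$, and apply (P). Implied constants below are independent of $\ell$ and $i$.

**Step 1: intervals on which $h$ is nearly linear.** Put $\psi=b_n^{\alpha-1}h'$. By (P3), $\psi$ is uniformly bounded. By (P4), $|\psi|\ge c/2$ on a proportion at least $2p$ of $J_i$, for some constant $p>0$.

Let $\omega$ be the modulus of continuity of $\phi'$ in $L^1(\mathbb R/\mathbb Z)$, and fix $M$. Use (P3) for the terms with $|m-n|>M$, and periodicity for the others. For large $i$ and $0\le s\le\tau/b_n$ this gives
$$\operatorname{avg}_{x\in J_i}|\psi(x+s)-\psi(x)|\le O(2^{-\kappa M})+C_M\,\omega(Q^M\tau).$$
Fix $M$, and then $\tau\in(0,1)$, so that the right side is at most $p\eta c/2$. Let $k$ be the largest integer with $t:=2^{k/\alpha}t_i\le\tau/b_n$. By Markov's inequality, a proportion at least $p$ of the points $x\in J_i$ satisfy
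$$|\psi(x)|\ge c/2,\qquad\operatorname{avg}_{[x,x+t]}|\psi-\psi(x)|\le\eta|\psi(x)|.\tag{4.2}$$

**Step 2: choice of a minimizing interval.** We have $t\asymp1/b_n$ and
$$\alpha\ell\log q-O(1)\le k\le\alpha\ell\log Q+O(1).$$
Put $N=\lfloor\frac14\alpha\ell\log q\rfloor$. For large $\ell$ we have $N\le k=O(N)$.

For each $\ell$, only finitely many $k$ occur. So we can fix $i=i(\ell)$ so large that the preceding estimates hold, that $t\le1$ and $r|u|\le|J_i|/\ell$, and that the average in Lemma 6 is at most $\beta N+\epsilon(k)+3$. Now let $\ell\to\infty$.

The function $x\mapsto H_N(f,[x,x+t])-\beta N+\epsilon(N)$ is nonnegative and has average $o(N)$ on $J_i$. Hence it is $o(N)$ outside a proportion $o(1)$ of $J_i$. Since $r|u|=o(|J_i|)$, we can choose $x$ satisfying (4.2) such that $I=[x,x+t]$ satisfies
$$H_N(f,I+ju)\le\beta N+o(N)\qquad(0\le j\le r).\tag{4.3}$$

**Step 3: an upper bound for the entropy of $h$.** We apply Proposition 5 to each interval $I+ju$, $0\le j<r$. Hypothesis (i) is (4.3).

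To check (ii), consider a level $0\le d<N$. Its atoms have length $s\asymp2^{-d/\alpha}/b_n$. Let $m$ be the largest index with $b_ms\le1$. Then
$$\frac d{\alpha\log Q}-O(1)\le m-n\le\frac\ell4+O(1).$$
On any interval of length $s$, the oscillation of $\Delta_uf_{m'}$ is
$$O\big(b_{m'}^{-\alpha}\min(\|ub_{m'}\|,\,b_{m'}s)\big).$$
For any fixed $L$, the terms with $|m'-m|>L$ contribute $O(q^{-L\min(\alpha,1-\alpha)}s^\alpha)$. If $m-n\ge L$ and $\ell$ is large, (P1) bounds the remaining terms by $C_L2^{-\kappa(m-n)}s^\alpha$. Since $s^\alpha\le2^{-d}t^\alpha$, hypothesis (ii) holds. In fact, for each tolerance there are only boundedly many exceptional levels $d$.

Put $Y_j=t^{-\alpha}f(X_I+ju)$. Proposition 5 and (4.3) give
$$H([Y_0]_N,\dots,[Y_r]_N)\le\beta N+o(N).$$
By (P2), $t^{-\alpha}h(X_I)=\sum_j(-1)^{r-j}\binom rjY_j+O(2^{-N})$. Therefore
$$H_N(h,I)\le\beta N+o(N).\tag{4.4}$$

**Step 4: a lower bound.** Apply the weak $(1,1)$ maximal inequality, with constant 2, to $(\psi-\psi(x))\mathbf 1_I$. By (4.2), all $y\in I$ outside a set of measure $4\eta t$ satisfy
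$$|h(y)-h(y')|\ge\tfrac12|\psi(x)|\,b_n^{1-\alpha}|y-y'|\qquad\text{for all }y'\in I.$$
For such $y$, the value taken by $[t^{-\alpha}h]_N$ at $y$ has probability $O(2^{-N})$. Hence $H_N(h,I)\ge(1-4\eta)(N-O(1))$. This contradicts (4.4). ∎

## 5. Proof of Theorem 1

We use Kronecker's theorem in the following form. A homomorphism from a subgroup of $\mathbb R$ to $\mathbb R/\mathbb Z$ can be approximated arbitrarily well, on any finite set, by maps $y\mapsto vy\bmod1$ with $v\in\mathbb R$.

A nontrivial cyclic group has a character that sends a given generator to distance at least $1/3$ from $0$. This gives:

**(K)** If $y$ is not an integer combination of $y_1,\dots,y_p$, there is $v\in\mathbb R$ with $\|vy\|>1/4$ and all $\|vy_j\|$ as small as we wish.

**Lemma 8.** *Let $c_0,c_1,\dots$ be positive numbers with $c_{j+1}\le c_j/q$, where $q>1$. There is $\kappa>0$ such that, for infinitely many $\ell$, some $v\in\mathbb R$ satisfies*
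$$\|vc_\ell\|>1/4,\qquad\|vc_{\ell-j}\|<2^{-\kappa j}\quad(1\le j\le\ell/2).$$

*Proof.* If for infinitely many $\ell$ the number $c_\ell$ is not an integer combination of the $c_m$ with $\ell/2\le m<\ell$, use (K).

Suppose instead that it is such a combination for all large $\ell$. By induction, for large $k$ the group $\Lambda_k$ generated by $\{c_m:m\ge k\}$ is generated by $c_k,\dots,c_{2k-1}$. The ranks of the $\Lambda_k$ are then finite and nonincreasing. So they equal some $d\ge1$ for all $k\ge k_1$, where $k_1$ is large.

Choose a basis $w=(w_1,\dots,w_d)$ of $\Lambda_{k_1}$. For $m\ge k_1$ write $c_m=z_m\cdot w$ with $z_m\in\mathbb Z^d$. For each $k\ge k_1$, some $d$ of the vectors $z_k,\dots,z_{2k-1}$ are linearly independent. Their determinant is a nonzero integer, and their components in the direction of $w$ are $O(q^{-k})$. Hence
$$1\le Cq^{-k}\max_{k\le m<2k}|z_m|^{d-1}.$$
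It follows that $d\ge2$. It also follows that, for small $\kappa>0$, some fixed coordinate $y_m$ of $z_m$ makes $|y_m|2^{-\kappa m}$ unbounded.

Taking the record values of this sequence, we find infinitely many $\ell\ge2k_1$ with $y_\ell\ne0$ and
$$|y_m|\le2^{-\kappa(\ell-m)}|y_\ell|\qquad(k_1\le m\le\ell).$$
The chosen coordinate, divided by $2y_\ell$, defines a homomorphism $\chi:\Lambda_{k_1}\to\mathbb R/\mathbb Z$. It satisfies $\chi(c_\ell)=1/2$ and $\|\chi(c_{\ell-j})\|\le2^{-\kappa j-1}$ for $1\le j\le\ell/2$. Kronecker's theorem now gives $v$. ∎

*Proof of Theorem 1.* We verify (P). Pass to a subsequence along which $b_{m_i-j}/b_{m_i}$ has a limit $c_j$ for every $j\ge0$. These limits satisfy the hypothesis of Lemma 8. Take $\kappa$, $\ell$ and $v$ from that lemma, and put $u=vc_\ell/b_n$ and $\ell'=\lfloor\ell/2\rfloor$. Then (P2) holds.

Since $ub_{n+j}\to vc_{\ell-j}$ as $i\to\infty$, (P1) holds for large $i$. Also $\|ub_n\|>1/4$.

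Choose $r$ with $Q2^{-\kappa r}\le2^{-\kappa}$. For $0\le j\le\ell'$,
$$\|\Delta_u^rf_{n+j}'\|_\infty=2\pi|a_{n+j}|\,b_{n+j}\,|e(ub_{n+j})-1|^r\le Cb_n^{1-\alpha}Q^j2^{-\kappa rj}.$$
This gives (P3).

Finally, $h'$ is a linear combination of the functions $e(\pm b_mx)$, and the moduli of its coefficients sum to $O(b_n^{1-\alpha})$. The coefficient of $e(b_nx)$ has modulus
$$\pi|a_n|\,b_n\,|e(ub_n)-1|^r\ge\pi A^{-1}b_n^{1-\alpha}.$$
Every other frequency is at distance at least $(1-1/q)b_n$ from $b_n$, and $b_n|J_i|\to\infty$. Averaging $h'(x)e(-b_nx)$ over $J_i$ therefore gives (P4). Proposition 7 completes the proof. ∎

## 6. Proof of Theorem 2

Let $\hat\phi(y)$ be the Fourier coefficient of $\phi$ for $y\in\mathbb Z$, and put $\hat\phi(y)=0$ for $y\notin\mathbb Z$. For $\xi\ne0$ define
$$\Gamma(\xi)=\sum_{j\in\mathbb Z}\lambda^j\hat\phi(\xi b^{-j}).$$
The terms vanish for large $j$ and are $O((\lambda b)^j)$ as $j\to-\infty$, so the series converges. Also $\Gamma(b\xi)=\lambda\Gamma(\xi)$.

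Suppose first that $\Gamma\equiv0$. Put $U(x)=\sum_{j\in\mathbb Z}\lambda^j(\phi(b^jx)-\phi(0))$. For each $y$, the function $\Delta_yU$ is a uniformly convergent sum of continuous periodic functions. Its mean is zero, and its Fourier–Bohr coefficient at $\xi\neq0$ is $(e(\xi y)-1)\Gamma(\xi)=0$.

By the uniqueness theorem for almost periodic functions, $\Delta_yU=0$. So $U\equiv0$, which is (1.1). The regularity statements follow term by term, since $\lambda b>1$. For analytic $\phi$, the series in (1.1) converges locally uniformly in a complex strip.

Now suppose that $\Gamma(\xi)\ne0$ for some $\xi$. We verify (P) with $b_m=b^m$ and $q=Q=b$. For fixed $\ell,\ell',v,r$ and $y=b^nx$ we have
$$b_n^{\alpha-1}h'(x)=\sum_{j=-n}^{\ell'}(\lambda b)^j\,(\Delta_{vb^j}^r\phi')(b^jy).$$
The lengths of the intervals $b^nJ_i$ tend to infinity. Averaging term by term and using dominated convergence, we get, as $i\to\infty$,
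$$b_n^{\alpha-1}\Big|\operatorname{avg}_{x\in J_i}h'(x)e(-\xi b^nx)\Big|\longrightarrow2\pi|\xi|\,|e(\xi v)-1|^r\,\Big|\sum_{j\le\ell'}\lambda^j\hat\phi(\xi b^{-j})\Big|.\tag{6.1}$$
Thus (P4) holds whenever $\|v\xi\|>1/4$ and the last sum equals $\Gamma(\xi)$.

**Case 1: $1/b$ is not an algebraic integer.** Then $b$ is not a unit of the Noetherian domain $\mathbb Z[b]$. By Krull's intersection theorem, $\bigcap_{k\ge0}b^k\mathbb Z[b]=\{0\}$. Replacing $\xi$ by a suitable $\xi b^{-k}$, we may assume $\xi\notin\mathbb Z[b]$. Then $\hat\phi(\xi b^{-j})=0$ for all $j\ge0$.

Take $r=1$ and $\ell'=-1$. By (K), choose $v$ with $\|v\xi\|>1/4$ and $\|vb^j\|\le b^{-\ell}$ for $0\le j\le\ell$. Then (P1), (P3) and (P4) hold. So does (P2), since
$$\sum_{m\ge n}\|\Delta_uf_m\|_\infty\le C\lambda^n(b^{-\ell}+\lambda^\ell).$$

**Case 2: $1/b$ is an algebraic integer.** The product of its conjugates is a nonzero integer, so $M_b>1$. Choose an embedding $\iota:\mathbb Q(b)\to\mathbb C$ with $|\iota(b)|=1/M_b$. Since $\Gamma(\xi)\neq0$, we have $\xi\in\mathbb Q(b)$.

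Apply Kronecker's theorem to the homomorphism $y\mapsto\frac12\operatorname{Re}\iota(y/\xi)\bmod1$. It gives $v$ with
$$\|v\xi\|>1/4,\qquad\|vb^j\|\le CM_b^{-j}\quad(0\le j\le\ell),$$
where $C$ does not depend on $\ell$.

Take $\ell'=\lfloor\ell/2\rfloor$ and $r=\lceil s-1\rceil$. Then (P1) and (P2) hold, and (P4) holds for large $\ell$. Property (P3) follows from $\|\Delta_w^r\phi'\|_\infty\le C\|w\|^{s-1}$ and $\lambda bM_b^{1-s}<1$.

In both cases Proposition 7 applies. This proves (a).

For (b), choose an integer $\xi\ne0$ with $\hat\phi(\xi)\ne0$. By hypothesis, $\xi b^{-j}$ is an integer for exactly one $j$, so $\Gamma(\xi)\ne0$. Both facts persist when $\xi$ is multiplied by a power of $b$. Thus only one term contributes to the limit (6.1), and inserting phases multiplies that term by a number of modulus one. So (6.1) remains valid. The bounds (P1)–(P3) do not involve the phases, and the same proof applies. ∎

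## 7. Proof of Theorem 3

Write $x_1x_2\dots$ for the base-$b$ digits of $x\in[0,1)$, and let $Tx=bx\bmod1$. Fix an integer $p\ge2$ with $1-1/p\ge\sigma$. Let $K$ be a large multiple of $p$, to be chosen below.

For $a\in\{0,1\}$, let $\mu_a$ be the law of a random $x$ with the following digits: $x_j=1$ if $j\le K$ or $p\mid j$; $x_{K+1}=a$; all other digits are independent and uniform. Put
$$\phi(x)=\mu_0([0,x])-\mu_1([0,x]),$$
extended periodically. Since $\mu_a(I)\le C|I|^{1-1/p}$ for all intervals $I$, the function $\phi$ is $\sigma$-Hölder. Hence $W$ is $\alpha$-Hölder.

The function $\phi$ is nonconstant. It vanishes unless $x$ begins with the word $1^K$, and it is constant on every cylinder whose word contains $0^p$.

**Box dimension.** Consider the $b^{n-p}$ cylinders of level $n$ whose words end in $0^p$. On each of them, all the functions $\phi\circ T^m$ with $m<n$ are constant. So $W$ has oscillation $\lambda^n\operatorname{osc}W$ there. We have $\operatorname{osc}W>0$, because $\phi=W-\lambda W\circ T$. Hence the box dimension is $2-\alpha$.

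**Hausdorff dimension.** Call a position $j$ *active* for $x$ if there is $0\le m<j$ such that $x_{m+1}\dots x_{m+K}=1^K$ and $x_{m+1}\dots x_{j-1}$ contains no $0^p$. For $0<\varepsilon<1/4$, let $A_n$ be the set of $x$ with at most $2\varepsilon n$ active positions in $[1,2n]$.

For $x\in A_n$, every run of active positions that starts by position $n$ ends before position $2n$. So the active positions in $[1,2n]$, together with their digits, determine $\sum_{m<n}\lambda^m\phi(T^mx)$. This sum therefore takes at most
$$\sum_{j\le2\varepsilon n}\binom{2n}jb^j\le b^{\delta n}$$
values on $A_n$. Here $\delta=\delta(\varepsilon)$ is independent of $K$ and tends to $0$ with $\varepsilon$.

The graph over $A_n$ is thus covered by $O(b^{(\alpha+\delta)n})$ squares of side $b^{-\alpha n}$. So the graph over $\limsup A_n$ has dimension at most $1+\delta/\alpha$. Fix $\varepsilon$ so that this is less than $2-\alpha$.

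Let $B$ be the set of $x$ for which either $x_1\dots x_R$ contains no $0^p$, or the word $1^K$ starts at one of the positions $1,\dots,R+1$. Choose $R$, and then $K$, so that $B$ has Lebesgue measure less than $\varepsilon/2$.

If $j>R$ is active, then $T^{j-R-1}x\in B$. So every $x\notin A_n$ lies in
$$B_n=\{x:\ T^mx\in B\text{ for at least }2\varepsilon n-R\text{ values of }m<2n\}.$$
Membership of $B$ depends on $R+K$ digits. Hoeffding's inequality, applied to each residue class of $m$ modulo $R+K$, gives $|B_n|\le Cb^{-2n\delta'}$ for some $0<\delta'<1$.

The set $B_n$ is a union of cylinders of level $2n+R+K$, and $W$ is $\alpha$-Hölder. So the graph over $B_n$ is covered by $O(b^{2n(2-\alpha-\delta')})$ squares of side $b^{-2n}$. Every point outside $\limsup A_n$ lies in $B_n$ for all large $n$. The graph over these points therefore has dimension at most $2-\alpha-\delta'$. Both parts of the graph have dimension less than $2-\alpha$. ∎
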